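# The dynamical Mordell–Lang conjecture for projective surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical Mordell–Lang conjecture for every endomorphism of every complex projective surface, and in particular for every endomorphism of $\mathbb P^2$. No hypothesis is made on the ramification, the singularities or the field of definition.

## 1. Introduction

Let $f$ be an endomorphism of a complex quasi-projective variety $X$, let $x\in X(\mathbb C)$, and let $V\subset X$ be Zariski closed. The dynamical Mordell–Lang conjecture [GT09] asserts that
$$\{n\ge 0: f^n(x)\in V\}$$
is a finite union of arithmetic progressions, where a single integer counts as a progression.

### Previous results

Benedetto, Ghioca, Kurlberg and Tucker [BGKT] proved cases of the conjecture for coordinatewise maps of $(\mathbb P^1)^g$, and identified ramification as the main obstacle. The principal cases known since are these:

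- étale maps (Bell–Ghioca–Tucker [BGT10]);
- polynomial endomorphisms of $\mathbb A^2$ (Xie [Xi17, Xi23]);
- coordinatewise maps of products of curves (a recent preprint of Y. Zhang [Zh26], after Xie–Yang–Zheng [XYZ26]), which includes the conjecture as stated in [BGKT];
- generic endomorphisms of $\mathbb P^N$ (Fakhruddin [Fa14]);
- dense orbits and curves, when no cohomological Lyapunov multiplier of any iterate is an integer (Xie–Yang [XY25]), a condition that excludes $\mathbb P^N$;
- curves, for large classes of polynomial maps of $\mathbb A^N$ that extend to $\mathbb P^N$ (Yang–Zheng [YZ26], who also mention an unpublished further extension for such "regular" maps).

In general the conjecture holds up to a set of density zero [BGT15]. To my knowledge it has remained open for endomorphisms of $\mathbb P^2$, even over $\mathbb Q$.

### The new result

**Theorem 1.** *The dynamical Mordell–Lang conjecture holds for every endomorphism of a complex projective surface. More generally, it holds whenever $X$ is projective and the Zariski closure of the orbit of $x$ has dimension at most $2$.*

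The theorem concerns morphisms of projective varieties. It does not cover maps with indeterminacy, so it does not contain Xie's theorem on $\mathbb A^2$. It follows from the next statement.

**Theorem 2.** *Let $f$ be an endomorphism of a normal complex projective surface $X$, and suppose that the orbit of $x\in X(\mathbb C)$ is Zariski dense. Then every curve in $X$ contains only finitely many points of that orbit.*

*Theorem 2 implies Theorem 1.* The closures of the tails of the orbit stabilize to a closed set whose components are permuted by $f$. Replace $f$ by an iterate, replace $x$ by finitely many points of its orbit, and induct on the dimension. We may then assume that $X$ is irreducible of dimension $1$ or $2$ and that the orbit is dense. Now $f$ lifts to the normalization, and the orbit visits each point at most once. By Theorem 2 it meets each proper closed subset finitely often. ∎

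### Outline and credits

Suppose that a curve $C$ contains infinitely many points of a dense orbit. Pulling back gives a tower $\cdots\to C_2\to C_1\to C$ of curves of genus at most one. Call a level of the tower *wandering* if the map there is ramified at a non-preperiodic point. The proof has three steps.

1. A $p$-adic argument shows that the wandering levels have positive upper density (§3).
2. The monodromy groups of the tower are then too complicated to act on a special surface. This forces many $C_m$ to lift, with bounded genus, to one surface of general type (§4).
3. Those $C_m$ therefore satisfy an algebraic differential equation invariant under an iterate of $f$. Such an equation is incompatible with wandering ramification (§5).

Several ingredients come from earlier work. The backward tower is used in [Xi17] and [YZ26]. Lemma 2.2 is a height argument in the spirit of [XY25], and Lemma 3.1 adapts the Chebotarev argument of [BGHKST]. A $p$-adic retraction onto an attractor appears in [Xi25], and ramification in critical residue classes is also exploited in [Zh26]. Deducing invariance from positive density follows [BGT15]. Combining differential equations with Jouanolou's theorem is Bogomolov's method [Bo77]. The use of infinitesimal symmetries goes back to Lie and to Gromov [Gr88].

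### Conventions

Curves are irreducible, and genus means geometric genus. A subset of $\mathbb N$ is **large** if it has positive upper density. We use three elementary facts.

- **(D1)** If a large set is split into finitely many pieces, one piece is large.
- **(D2)** If $S$ is large and $N\ge1$, then for some $k$ the set of $m$ with $|S\cap(m,m+k]|\ge N$ is large. Otherwise averaging would bound the upper density of $S$ by $N/k$ for every $k$.
- **(D3)** If $S$ is large, then $\{m\in S:m+j\in S\}$ is large for some $j\ge1$. This follows from (D1) and (D2).

## 2. The tower

For the rest of the paper, assume that Theorem 2 fails. Put $x_n=f^n(x)$, and let $C$ be a curve containing infinitely many $x_n$. The endomorphism $f$ is surjective, hence finite. Let $d$ be its degree. Automorphisms are covered by [BGT10], so $d\ge2$.

Fix a very ample class $H$. Choose a finitely generated field $K\subset\mathbb C$ over which $X,f,x,C,H$, the singular points of $X$, and generators of its Néron–Severi group are defined.

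We use Moriwaki's heights over $K$ [Mo00]. They assign to each line bundle $L$ on a projective $K$-variety a function $h_L$ on $\overline K$-points, additively and functorially up to $O(1)$. For ample $L$, the function $h_L$ is bounded below and has the Northcott property: there are finitely many points of bounded height and bounded degree over $K$. It follows formally that on a curve, $h_{L'}/h_L\to\deg L'/\deg L$ as $h_L\to\infty$.

**Lemma 2.1.** *There are pairwise distinct curves $C_m\subset X$ $(m\in\mathbb Z)$, defined over $K$ and of genus at most $1$, with $C_0=C$ and $f(C_m)=C_{m-1}$. There is a sequence $n_i\to\infty$ such that, for each $m$, we have $x_{n_i-m}\in C_m$ for all sufficiently large $i$.*

*Proof.* For $m\le0$ put $C_m=f^{|m|}(C)$. For $m>0$ choose components of successive preimages by the pigeonhole principle, and take a diagonal sequence. Each $C_m$ has infinitely many $K$-points. It is therefore defined over $K$, and has genus at most $1$ by Faltings' theorem over finitely generated fields [FW84, Ch. VI]. If two of the curves coincided, $C$ would be preperiodic and the orbit would not be dense. ∎

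In particular no $C_m$ is periodic. Hence no $C_m$ contains $x_n$ for all $n$ in an infinite arithmetic progression.

Let $\nu:Y_m\to C_m$ be the normalization and $\varphi_m:Y_m\to Y_{m-1}$ the induced map. Then $\deg\varphi_m\le d$. By Riemann–Hurwitz, $\varphi_m$ has at most $2d$ ramification points. Consequently **each ramification point has degree at most $2d$ over $K$**. Define
$$W=\{m\ge1:\ \varphi_m\text{ has a ramification point } z\text{ with }\nu(z)\text{ not preperiodic}\}.$$
Define $\delta_m$ for $m\in\mathbb Z$ by $\delta_0=1$ and $\delta_m/\delta_{m-1}=\deg\varphi_m$.

**Lemma 2.2.** *All eigenvalues of $f^*$ on $N^1(X)_{\mathbb R}$ have modulus $\lambda=\sqrt d$. There is a constant $c$ such that*
$$H\cdot C_m\le c\,\delta_m\lambda^{-m}\qquad(m\in\mathbb Z).\tag{1}$$

*Proof.* First we show that every nonzero nef eigenvector $D$ of $f^*$ has $D\cdot C>0$. Otherwise $D\cdot f^j(C)=0$ for all $j\ge0$. On a resolution of $X$, the strict transforms of these curves lie in $D^\perp$, which is negative semidefinite by the Hodge index theorem. Their pairwise products are nonnegative. A Euclidean space contains no infinite family of nonzero vectors with pairwise nonpositive products. So all but finitely many of these curves lie in the radical of $D^\perp$, and are pairwise disjoint. But if $x_n,x_{n'}\in C$ with $n<n'$, then
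$$x_{n'+j}\in f^j(C)\cap f^{j+n'-n}(C),$$
and this is a smooth point of $X$ for large $j$. This is a contradiction.

Both $f^*$ and its inverse preserve the nef cone. By the Perron–Frobenius theorem for cones, there are nef eigenvectors $D_+,D_-$ whose eigenvalues $\beta_+,\beta_-$ are the largest and smallest moduli of eigenvalues. Since $f^*$ multiplies the intersection form by $d$, we have $\beta_-\le\sqrt d\le\beta_+$.

The group $\operatorname{Pic}(X_K)$ is finitely generated, by the Mordell–Weil–Néron theorem and the theorem of the base. Put $\mathcal V=\operatorname{Hom}(\operatorname{Pic}(X_K),\mathbb R)$, and let $M$ be the transpose of $f^*$. Curves have classes in $\mathcal V$, and $[C_m]=\delta_mM^{-m}[C]$. Heights give a map $v:X(K)\to\mathcal V$ with
$$v(f(y))=Mv(y)+O(1),\qquad \frac{v(x_{n_i})}{h_H(x_{n_i})}\longrightarrow\frac{[C]}{H\cdot C}.$$

Split $\mathcal V=\mathcal V_+\oplus\mathcal V_0$ according to eigenvalues of modulus $>1$ and $\le1$. The $\mathcal V_+$-component of $v(x_n)$ is $M^nw+O(1)$ for some $w\in\mathcal V_+$. The other component grows at most polynomially. If $w=0$, then $[C]\in\mathcal V_0$. This contradicts the exponential growth of $D_+\cdot M^j[C]=\beta_+^j\,D_+\cdot C$.

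So $w\ne0$. The Jordan form gives $v(x_n)=n^s\lambda^n(w_n+o(1))$ for some $s\ge0$ and $\lambda>1$. Here $w_n$ stays in a compact subset of $\mathcal V'\setminus\{0\}$, where $\mathcal V'$ is the real part of the span of the eigenvectors with eigenvalues of modulus $\lambda$. Hence $[C]\in\mathcal V'$, and $\|M^j[C]\|=O(\lambda^j)$ for all $j\in\mathbb Z$. This gives (1). Pairing with $D_\pm$ gives $\beta_+=\beta_-=\lambda$, so $\lambda=\sqrt d$. ∎

**Lemma 2.3.**

*(a) The periodic points have bounded height. So do the iterated preimages of any finite subset of $X(\overline K)$.*

*(b) $H\cdot C_m\to\infty$ as $m\to+\infty$.*

*Proof.* By Lemma 2.2, $(f^*)^{-k}H\to0$. So $(f^k)^*H-2H$ is ample for some $k$, and $h_H\circ f^k\ge2h_H-O(1)$. This proves (a).

For (b), embed $X$ by $H$, and suppose that infinitely many $C_m$ with $m\geq0$ have degree at most $e$. Fix $e^2+1$ points of $C(\overline K)$ and choose preimages on $C_m$. These have bounded height by (a). By Bézout's theorem, a form of degree $e$ vanishes on $C_m$ exactly when it vanishes at these preimages. The space of such forms is thus a $K$-point of bounded height on a Grassmannian. It determines $C_m$, which contradicts the Northcott property. ∎

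## 3. Wandering levels are frequent

**Proposition 3.** *The set $W$ is large.*

### 3.1. Choice of a prime

Let $\Pi$ be the set of periodic points of degree at most $2d$ over $K$. It is finite by Lemma 2.3. It satisfies $f(\Pi)=\Pi$ and contains every periodic singular point.

**Lemma 3.1.** *There are a prime $p>d$, a finite unramified extension $E/\mathbb Q_p$ with ring of integers $\mathcal O$, an embedding $K\subset E$, and a flat projective model of $X$ over $\mathcal O$ with the following properties. The map $f$ extends to a finite endomorphism of the model. The cycle $\Gamma$ into which the reduced orbit falls contains a smooth point of the special fibre, and contains no reduction of a point of $\Pi$.*

*Proof.* Let $K'/K$ be a finite extension over which the points of $f^{-1}(\Pi)$ are rational. Spread everything out to a flat projective scheme $\mathcal X$ with a finite endomorphism, over a smooth finitely generated $\mathbb Z[1/d!]$-algebra $A$ with fraction field $K'$. After localizing $A$, we may assume that in every fibre:

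- the points of $f^{-1}(\Pi)\cup\operatorname{Sing}X\cup f(\operatorname{Sing}X)$ remain distinct;
- the singular locus and the preimage of $\Pi$ are the reductions of $\operatorname{Sing}X$ and $f^{-1}(\Pi)$.

A cycle of singular points in a fibre then comes from $\Pi$. So we need a closed point of $\operatorname{Spec}A$ modulo which the orbit avoids $\Pi$.

Put $\Sigma=f^{-1}(\Pi)\setminus\Pi$. Fix any closed point $\mathfrak q$, with residue field $k(\mathfrak q)$, and put $N=|\mathcal X(k(\mathfrak q))|$. No point of $\Sigma$ is periodic modulo $\mathfrak q$. Hence the finite $A$-scheme $T=f^{-N}(\Sigma)$ has no $k(\mathfrak q)$-point. Let $L/K'$ be a finite Galois extension splitting its generic fibre. Choose $\sigma\in\operatorname{Gal}(L/K')$ inducing Frobenius at a prime above $\mathfrak q$. Then $\sigma$ fixes no point of $T(L)$.

By Chebotarev's theorem for schemes [Se65], the closed points $\mathfrak p$ with Frobenius conjugate to $\sigma$ are Zariski dense. For a sufficiently general such $\mathfrak p$, we have $T(k(\mathfrak p))=\emptyset$, and $x_0,\dots,x_N$ avoid $\Pi$ modulo $\mathfrak p$. If $x_n$ were the first orbit point in $\Pi$ modulo $\mathfrak p$, then $x_{n-1-N}$ would give a point of $T(k(\mathfrak p))$. So the orbit avoids $\Pi$ modulo $\mathfrak p$.

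Let $\mathcal O$ be the ring of Witt vectors of $k(\mathfrak p)$. Choose étale coordinates for $A$ over $\mathbb Z$ at $\mathfrak p$, and lift their residues to algebraically independent elements of $\mathcal O$. Hensel's lemma gives an injection $A\to\mathcal O$ lifting $A\to k(\mathfrak p)$. ∎

Extend the embedding $K'\subset E$ to $\overline K\subset\mathbb C_p$. A preperiodic point of degree at most $2d$ eventually maps into $\Pi$. Therefore:

> **(∗)** If $z$ is a ramification point of $\varphi_m$ and $\nu(z)$ reduces into $\Gamma$, then $\nu(z)$ is not preperiodic. In particular $m\in W$ if $m\ge1$.

### 3.2. Coordinates and discs

Let $U$ be the residue class of a smooth point of $\Gamma$. It is an open unit bidisc, and the completed local ring is $\mathcal O[[a,b]]$, with maximal ideal $\mathfrak m=(p,a,b)$. An iterate $F=f^k$ acts on this ring.

The monoid of local $\mathcal O$-algebra endomorphisms is profinite. So $F^{n!}$ converges to an idempotent $\epsilon$ commuting with $F$. Move a fixed point of $\epsilon$ to the origin and diagonalize its differential over $\mathcal O$. Replace a coordinate $u$ by $u\circ\epsilon$ if its eigenvalue is $1$, and by $u-u\circ\epsilon$ if its eigenvalue is $0$. In the new coordinates,
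$$\epsilon(a,b)=(a,b),\qquad (0,0),\qquad\text{or}\qquad(a,0).$$
Replacing $k$ by a multiple, we may assume $F\equiv\epsilon\pmod{\mathfrak m^2}$.

In this section we may shift the indices of the tower and pass to subsequences of $(n_i)$. So assume $x_{n_i}\in U$. By compactness, assume also that for each $m$ the lifts of $x_{n_i-m}$ converge to a point $y_m\in Y_m(E)$. Then $\varphi_m(y_m)=y_{m-1}$. Write $Y^j=Y_{jk}$ and $y^j=y_{jk}$, so that $\nu(y^j)\in U$.

Let $\mathbb D$ be the closed unit disc. A **disc at stage $j$** is a nonconstant $E$-analytic map $\eta:\mathbb D\to Y^j$ with $\eta(0)=y^j$ and $\nu\eta(\mathbb D)\subset U$. The map $\nu\eta$ is a pair of series in $E\langle\tau\rangle$ of supremum norm less than $1$. Hence
$$\|\nu\eta\|\le|p|.\tag{2}$$

**Lemma 3.2.** *Let $\eta$ be a disc at stage $j$, and let $\psi:Y^{j+l}\to Y^j$ be the tower map. Suppose that $\eta$ does not lift to a disc at stage $j+l$. Then $\psi$ is ramified on the connected component of $\psi^{-1}(\eta(\mathbb D))$ containing $y^{j+l}$, and $W$ meets $(jk,(j+l)k]$.*

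*Proof.* Let $\mathbb D'$ be the connected component of $\mathbb D\times_{Y^j}Y^{j+l}$ through $(0,y^{j+l})$. It is geometrically connected, since it has an $E$-point. Its image in $X$ lies in finitely many residue classes, because $f$ is finite on the special fibre. By connectedness that image lies in $U$.

Suppose $\psi$ is unramified on the image of $\mathbb D'$. Then $\mathbb D'\to\mathbb D$ is finite étale. Its monodromy group has order prime to $p$, since $\psi$ is a composition of maps of degree at most $d<p$. Such a cover of a disc over $\mathbb C_p$ is trivial [Be93, §6.3]. So $\mathbb D'\cong\mathbb D$ and $\eta$ lifts. Thus $\psi$ is ramified on the image of $\mathbb D'$, and (∗) applies. ∎

We now treat the three forms of $\epsilon$.

### 3.3. The case $\epsilon(a,b)=(a,b)$

Here $p^{-1}F(pz)\equiv z\pmod p$, and $p$ is odd. By Poonen's interpolation theorem [Po14], for $z\in U(E)$ the sequence $F^n(z)$ is given by power series in $n$ converging on $\mathbb D$. Take $z=x_{n_1}$. An equation of $C$ vanishes at $F^n(z)$ for infinitely many $n$, hence for all $n$. Then $C$ contains a whole progression of the orbit. So this case does not occur.

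### 3.4. The case $\epsilon(a,b)=(0,0)$

Here $F(0)=0$, and
$$\|F(z)\|\le|p|\,\|z\|\qquad\text{for }\|z\|\le|p|.\tag{3}$$
Thus $\nu(y^j)=0$ for all $j$, and every $\nu(y_m)$ is periodic. By (∗), no $y_m$ is a ramification point.

**The differential $dF(0)$ is invertible.** Since the tower is unramified at the $y_m$, there are nonconstant formal arcs $\gamma_j$ in $C_{jk}$ through $0$ with $F\gamma_{j+1}=\gamma_j$.

Suppose $dF(0)$ is singular. Let $\mathfrak n=(a,b)\subset E[[a,b]]$. The generalized kernels of $F^*$ on the spaces $\mathfrak n/\mathfrak n^i$ form a surjective inverse system, nonzero for $i=2$. So there is $\chi\in\mathfrak n\setminus\mathfrak n^2$ with $\chi\circ F^j\to0$ in the $\mathfrak n$-adic topology. Since $\chi\gamma_0=\chi F^j\gamma_j$ for all $j$, we get $\chi\gamma_0=0$. Likewise $\chi F\gamma_0=0$. Thus $C$ and $F(C)$ both contain the smooth formal curve $\chi=0$. They are therefore equal, a contradiction.

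**Constructing discs of definite size.** Choose $r>0$ and an integer $c\ge1$ with $|p|^{-c}r\le|p|$, such that the local inverse of $F$ is analytic on $\|z\|\le r$ and satisfies $\|F^{-1}(z)\|\le|p|^{-c}\|z\|$ there.

We construct discs $\eta_j$ at stage $j$ with $\|\nu\eta_j\|\le r$, starting from any such $\eta_0$. Given $\eta_j$, its germ at $0$ lifts through $y^{j+1}$, and the image of this lift in $X$ is $F^{-1}\nu\eta_j$. By the identity theorem, $F^{-1}\nu\eta_j$ maps all of $\mathbb D$ into $C_{(j+1)k}$. It therefore factors through the normalization. This gives a disc $\eta'_{j+1}$ lifting $\eta_j$.

If $\|\nu\eta'_{j+1}\|\le r$, put $\eta_{j+1}=\eta'_{j+1}$. Otherwise call $j+1$ a *cut*, and put $\eta_{j+1}(\tau)=\eta'_{j+1}(p^c\tau)$. In both cases $\|\nu\eta_{j+1}\|\le r$.

Let $\kappa(j)$ be the number of cuts up to $j$. Then
$$F^j\nu\eta_j(\tau)=\nu\eta_0(p^{c\kappa(j)}\tau).$$
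The left side has norm at most $|p|^j$, by (3). If $\tau^e$ occurs in $\nu\eta_0$, the right side has norm at least a positive constant times $|p|^{ce\kappa(j)}$. So the cuts have positive lower density.

Choose $l$ with $|p|^{l+1}\le r$. If $j$ is a cut, (2) and (3) show that $\eta'_j$ does not lift to stage $j+l$. By Lemma 3.2, $W$ meets $(jk,(j+l)k]$. Hence $W$ is large.

### 3.5. The case $\epsilon(a,b)=(a,0)$

Since $F$ commutes with $\epsilon$, we have
$$F(a,b)=(F_1(a),F_2(a,b)),\qquad F_2\in b\,\mathfrak m.$$
The series $F_1$ defines an automorphism of $\mathcal O[[a]]$ and preserves the disc $|a|\le|p|$. Since $F$ is finite on the special fibre, $F_2(0,b)\bmod p$ has finite order $e\ge2$. So there is $u\in\mathcal O^\times$ such that, for $|a|\le|p|$ and $|b|<1$,
$$|F_2-ub^e|\le\max(|p||b|,|b|^{e+1}).$$
Put $\rho_j=|p|^{1/e^j}$ and $\Delta_j=\{|a|\le|p|,\ |b|\le\rho_j\}$. Then
$$F^{-1}(\Delta_j)\cap U=\Delta_{j+1},\qquad \|F_2-ub^e\|_{\Delta_{j+1}}<\rho_j,\qquad \|b\circ F^l\|_{\Delta_0}\le|p|^{l+1}.\tag{4}$$

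**Step 1: locally, the tower consists of full preimages.** The ring $\mathcal O[[a,b]]$ is factorial. After passing to a diagonal subsequence, a local equation of $C_{jk}$ has a prime factor $Q_j$ vanishing at $x_{n_i-jk}$ for all large $i$. Coprime elements have only finitely many common zeros in $U(E)$. Hence $Q_{j+1}$ divides $Q_j\circ F$.

No $Q_j$ is associate to $b$. Indeed, $\{b=0\}$ is $F$-invariant, so $C_{jk}$ would then contain a progression of the orbit. Thus $Q_j(a,0)\ne0$, and $Q_{j+1}(a,0)$ divides $Q_j(F_1(a),0)$.

The number of prime factors of $Q_j(a,0)$ in $\mathcal O[[a]]$, counted with multiplicity, is therefore nonincreasing. Once it is constant, the quotient $(Q_j\circ F)/Q_{j+1}$ is a unit modulo $b$, and so is a unit. After shifting indices we may assume $Q_j=Q_0\circ F^j$ for all $j\geq 0$.

By the last estimate in (4), a further shift gives $\|Q_0-Q_0(a,0)\|_{\Delta_0}<\|Q_0(a,0)\|_{\Delta_0}$. Composing with $F^j$ gives the same inequality for $Q_j$ on $\Delta_j$. Let $\mu$ be the number of zeros of $Q_0(a,0)$ in $|a|\le|p|$, with multiplicity. By Weierstrass preparation, $\{Q_j=0\}\cap\Delta_j$ is finite of degree $\mu$ over the disc $|b|\le\rho_j$.

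**Step 2: a tower of affinoids.** Work over $\mathbb C_p$. Let $V_j\subset Y^j$ be the connected component of $\nu^{-1}(\Delta_j)$ containing $y^j$. It is an affinoid. The function $Q_j\circ\nu$ vanishes on it, because its zeros accumulate at $y^j$. Since $\nu$ is finite and generically injective,
$$b:V_j\longrightarrow\{|b|\le\rho_j\}$$
is finite, of some degree $\mu_j$ with $1\le\mu_j\le\mu$.

By (4), $V_{j+1}$ is a connected component of the preimage of $V_j$. Let $e_j$ be the degree of $\psi:V_{j+1}\to V_j$, and let $r_j$ be the degree of its ramification divisor. By (4) and Rouché's principle, $F_2$ and $b^e$ have the same number of zeros on $V_{j+1}$. Thus $e_j\mu_j=e\mu_{j+1}$, and
$$e_je_{j+1}\cdots e_{j+l-1}\ge e^l/\mu.\tag{5}$$

**Step 3: $r_j>0$ for infinitely many $j$.** Otherwise, for large $j$, Lemma 3.2 lifts a small embedded disc about $y^j$ in $V_j$ to every higher stage. By (2) and (4), $b$ vanishes on this disc. The disc contains infinitely many of the points $x_{n_i-jk}$. So $b$ and $Q_j$ are not coprime, contrary to Step 1.

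It follows that every $Y_m$ has genus $0$. Indeed, above a curve of genus $1$ the whole tower would be unramified.

**Step 4: Riemann–Hurwitz.** Now $V_j$ is the complement in $\mathbb P^1$ of $q_j\ge1$ disjoint open discs, its *holes*. The holes correspond to the points at infinity of the canonical reduction of $V_j$. That reduction is finite of degree at most $\mu$ over $\mathbb A^1$. Hence $q_j\le\mu$. We have the tame Riemann–Hurwitz formula
$$q_{j+1}-2=e_j(q_j-2)+r_j.\tag{6}$$

For completeness, here is a proof. Let $\omega\ne0$ be a rational differential on $Y^j$. For a hole $\mathfrak h=\{|t|<1\}$, put $o_{\mathfrak h}(\omega)=1+\deg(\operatorname{div}\omega|_{\mathfrak h})$. This is the exponent of the dominant monomial of $\omega/(dt/t)$ on a thin annulus just inside the boundary of $\mathfrak h$. Since $\deg\operatorname{div}\omega=-2$,
$$\deg(\operatorname{div}\omega|_{V_j})+\sum_{\mathfrak h}o_{\mathfrak h}(\omega)=q_j-2.$$
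The map $\psi$ sends such an annulus in a hole $\mathfrak h'$ of $V_{j+1}$ to one in a hole $\mathfrak h$ of $V_j$, with some degree $n$. The degrees over a given $\mathfrak h$ sum to $e_j$. Each $n$ is a product of integers at most $d$, so is prime to $p$. Therefore $o_{\mathfrak h'}(\psi^*\omega)=n\,o_{\mathfrak h}(\omega)$. Applying the displayed identity to $\omega$ and $\psi^*\omega$ gives (6).

If some $q_j\ge2$, then (6) and Step 3 make the $q_j$ unbounded. So $q_j=1$ and $r_j=e_j-1$ for all $j$. Choose $l$ with $e^l>\mu$. By (5), among any $l$ consecutive indices $j$ there is one with $r_j>0$. By (∗), $W$ has bounded gaps. This completes the proof of Proposition 3. ∎

## 4. Monodromy

From now on we work over $\mathbb C$.

**Lemma 4.1.**

*(a) The map $f$ is ramified along a curve $R$ that is not preperiodic.*

*(b) For every $N$ there is $k$ such that, for a large set of $m$, the map $Y_{m+k}\to Y_m$ has at least $N$ branch points.*

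*Proof.* For $m\in W$ choose a ramification point $z_m$ of $\varphi_m$ such that $w_m=\nu(z_m)$ is not preperiodic.

The indices $m$ for which $w_m$ lies in a given finite set have density zero. Indeed, if $w_m=w_{m+j}=w$, then $f^{m+j}(w)$ lies in the finite set $C_0\cap C_{-j}$. For fixed $w$ and $j\ge1$ this allows only finitely many $m$. Now apply (D3).

The map $f$ is not étale at $w_m$. So there are a curve $R$ in the non-étale locus and a large set $W'\subset W$ with $w_m\in R$ for $m\in W'$. If $R$ were preperiodic, the points $f^m(w_m)$ would lie in the finite set $C\cap\bigcup_n f^n(R)$. The $w_m$ would then have bounded height, by Lemma 2.3, and degree at most $2d$. They would form a finite set, which is impossible. This proves (a).

For (b), choose $k$ by applying (D2) to $W'$. Suppose $m+i,m+j\in W'$ with $1\le i<j\le k$, and suppose that $z_{m+i}$ and $z_{m+j}$ have the same image in $Y_m$. Then $w_{m+i}$ lies in the finite set $f^{-i}(f^i(R)\cap f^j(R))$. This happens only for a set of $m$ of density zero. For all other $m$ these images are distinct branch points. ∎

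Call a surface *special* if its smooth projective models are not of general type and do not dominate a curve of genus at least $2$.

**Lemma 4.2.** *There is an absolute constant $\theta>0$ with the following property. Let $G$ be a finite group of birational automorphisms of a special surface, acting faithfully and transitively on a set $\Omega$. Then every $g\ne1$ in $G$ moves at least $\theta|\Omega|$ points.*

*Proof.* We claim that $G$ has a subnormal series of length at most $4$ in which each factor is either abelian on at most $4$ generators, or of absolutely bounded order. We use the classification of surfaces.

- On a rational surface, $G$ has a normal abelian subgroup of rank at most $2$ and bounded index, by Serre [Se09, Thm. 5.3].
- On a K3 surface, $G$ embeds in $\mathrm{GL}_{22}(\mathbb Z)$, so has bounded order. For an Enriques surface, pass to the K3 cover.
- On an abelian surface, $G$ modulo translations embeds in $\mathrm{GL}_4(\mathbb Z)$.
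- In the remaining cases $G$ preserves the Albanese or Iitaka fibration, whose base and generic fibre have genus at most $1$. A finite group of automorphisms of such a curve has a normal abelian subgroup of rank at most $2$ and index at most $60$.

This proves the claim. Let $G_0$ be the solvable radical of $G$. An absolute constant $c$ then bounds the derived length of $G_0$, the rank of every abelian subgroup of $G$, and the index $[G:G_0]$. For the last bound, the socle of $G/G_0$ is a product of nonabelian simple groups. It has bounded order by Jordan–Hölder, and $G/G_0$ acts faithfully on it.

Suppose $g\ne1$ moves a proportion $\vartheta$ of $\Omega$. The supports of its conjugates cover $\Omega$. If $g$ centralizes $G_0$, it has at most $c$ conjugates, so $\vartheta\ge1/c$.

Otherwise some commutator of $g$ with an element of $G_0$ is nontrivial. It lies in $G_0$ and moves a proportion at most $2\vartheta$. As long as the $G$-conjugates of the current element do not all commute, replace it by a nontrivial commutator of two of them. Each replacement at most doubles the size of the support and descends one step in the derived series of $G_0$.

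We end with a nontrivial element whose conjugates commute, moving a proportion at most $2^c\vartheta$. Replace it by a power of prime order. Its normal closure is elementary abelian, so is generated by at most $c$ conjugates. A nontrivial normal subgroup has no fixed point on $\Omega$. Hence $c\,2^c\vartheta\ge1$. ∎

**Proposition 4.3.** *There are a normal projective surface $Z$ whose resolution is of general type, a finite surjection $\pi:Z\to X$, a large set $S$, and curves $B_m\subset Z$ $(m\in S)$ of bounded genus with $\pi(B_m)=C_m$.*

*Proof.* **Construction of $Z$.** Take $N>4/\theta$, and take $k$ and a large set of $m$ from Lemma 4.1(b). Let
$$\widehat X\longrightarrow X\xrightarrow{\,f^k\,}X$$
be the Galois closure of $f^k$. Let $\mathfrak G$ be its group and $\mathfrak G_1$ the subgroup belonging to the middle copy of $X$.

For all but finitely many $m$, this cover is étale over the generic point of $C_m$. Choose a curve $\widehat C\subset\widehat X$ above $C_{m+k}$, with stabilizer $D\subset\mathfrak G$. By (D1) we may assume that $D$ is independent of $m$. The extension $\mathbb C(\widehat C)/\mathbb C(C_m)$ is Galois with group $D$, and $\mathbb C(C_{m+k})$ is the fixed field of $D\cap\mathfrak G_1$.

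Let $D_0$ be the largest normal subgroup of $D$ contained in $\mathfrak G_1$. Then $G=D/D_0$ is the monodromy group of $Y_{m+k}\to Y_m$. It also acts faithfully on $Z=\widehat X/D_0$.

Let $\pi$ be the map from $Z$ to the middle copy of $X$, and let $B_{m+k}$ be the image of $\widehat C$. Let $S$ be the set of these indices $m+k$. The curve $B_{m+k}$ is birational to the Galois closure of $Y_{m+k}\to Y_m$. That cover has degree at most $|\mathfrak G|$ and at most $2dk$ branch points. So its genus is bounded.

Suppose $Z$ is special, and let $\delta$ be the degree of $Y_{m+k}\to Y_m$. By Lemma 4.2, each branch point contributes at least $\theta\delta/2$ to the degree of the ramification divisor. That degree is at most $2\delta$, which contradicts $N>4/\theta$. So $Z$ is not special.

**$Z$ does not dominate a curve of genus at least $2$.** Suppose it does. By Riemann–Hurwitz, the $B_m$ have bounded degree over that curve. So there is a nonconstant $u\in\mathbb C(Z)$ with $\deg(u|_{B_m})$ bounded. Components of fibres of $u$ have bounded degree. By Lemma 2.3(b), $u|_{B_m}$ is therefore nonconstant for large $m$.

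By (D3), choose $j\ge1$ with $m,m+j\in S$ for infinitely many $m$. For each such $m$, the fibre product
$$\{(z_1,z_2)\in Z\times Z:\pi(z_1)=f^j\pi(z_2)\}$$
contains a curve lying over both $B_m$ and $B_{m+j}$. Infinitely many of these curves lie on one irreducible component. Let $Z'$ be its normalization, with finite surjections $\pi_1,\pi_2:Z'\to Z$. Put $u_i=u\circ\pi_i$.

The functions $u_1,u_2$ have bounded degree on a sequence of curves of unbounded degree in $Z'$. So $(u_1,u_2):Z'\dashrightarrow\mathbb P^1\times\mathbb P^1$ is not generically finite, and it factors through a curve. Hence there is $\kappa>0$ such that
$$\deg(u_1|_{B'})=\kappa\deg(u_2|_{B'})\qquad\text{for every curve }B'\subset Z'.\tag{7}$$

For any curve $B\subset Z$ over $C_n$, with $n\in\mathbb Z$, put
$$t(B)=\frac{\deg(u|_B)}{\delta_n\deg(B\to C_n)}.$$
Since $\deg(u|_B)=O(\pi^*H\cdot B)$, inequality (1) gives $t(B)=O(\lambda^{-n})$.

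Choose $B'\subset Z'$ with $\pi_2(B')=B$. The curve $B^-=\pi_1(B')$ lies over $C_{n-j}$, and (7) gives $t(B^-)=\kappa\,t(B)$. Apply this operation $l$ times to $B_m$, for large $m\in S$. We obtain
$$0<\kappa^l\,t(B_m)=O(\lambda^{lj-m}).$$
Letting $l\to\infty$ shows that $\kappa\le\lambda^j$.

Now take $l=\lfloor m/j\rfloor$. The resulting curve lies over one of $C_0,\dots,C_{j-1}$. Its value of $t$ is positive, and so is bounded below independently of $m$. Thus $t(B_m)\ge c'\lambda^{-m}$ for some $c'>0$. But $t(B_m)=O(1/\delta_m)$, so $\delta_m=O(\lambda^m)$ on $S$. By (1), $H\cdot C_m$ is bounded on $S$. This contradicts Lemma 2.3(b).

Hence $Z$ is of general type. ∎

## 5. An invariant differential equation

Let $J_r$ be the bundle of $r$-jets of holomorphic arcs in the smooth locus of $X$. Choose étale coordinates $s,t$ on a dense affine open set $X^\circ$, which we shrink as needed. The fibres of $J_r$ have coordinates $s',t',\dots,s^{(r)},t^{(r)}$. We give $s^{(i)}$ and $t^{(i)}$ weight $i$. A *jet differential* is a weighted homogeneous polynomial in these coordinates whose coefficients are functions on the surface.

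Where $s'\ne0$, we may instead use the coordinates $s',\dots,s^{(r)}$ and $t_i=d^it/ds^i$ for $1\le i\le r$. For large $m$ the function $s$ is nonconstant on $C_m$, by Lemma 2.3(b). The $t_i$ then lift $C_m$ to a curve $C_m^{(r)}\subset X^\circ\times\mathbb C^r$. The variety of jets of arcs in $C_m$ is, birationally, the product of $C_m^{(r)}$ with the space of $(s',\dots,s^{(r)})$.

**Proposition 5.1.** *There are $r\ge2$, an iterate $F$ of $f$, and an irreducible polynomial $Q\in\mathbb C(X)[t_1,\dots,t_r]$ involving $t_r$, with the following property. If $P$ is the irreducible rational jet differential defining the hypersurface $Q=0$ in $J_r$, then $F^*P\in\mathbb C(X)^\times P$.*

*Proof.* Let $\widetilde Z$ be a resolution of the surface in Proposition 4.3, and let $A$ be ample on it. By the theorem of Green and Griffiths [GG80] (see also [De11]), a surface of general type carries a nonzero global jet differential with values in $A^{-1}$, of some order $r$ and weight $w$.

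Pull this differential back to the normalization $\widetilde B_m$ of $B_m$. The result is a section of a bundle filtered by line bundles of the form $K_{\widetilde B_m}^{\otimes i}\otimes A^{-1}$ with $0\le i\le w$. The genus is bounded and $A\cdot\widetilde B_m\to\infty$. So these line bundles have negative degree for large $m$, and the section vanishes. The jets of these $B_m$ thus lie in a fixed hypersurface. Projecting to $X$, we conclude that for some large set $S$,
$$\bigcup_{m\in S}C_m^{(r)}\ \text{ is not Zariski dense in }X^\circ\times\mathbb C^r.$$

Take the least $r$ for which some large set $S$ has this property. The $C_m$ are distinct, so $r\ge1$. By (D1), we may assume that all these lifts lie in one irreducible hypersurface $\mathcal Y$.

By minimality, the lifts indexed by any large subset of $S$ have dense projection to $X^\circ\times\mathbb C^{r-1}$. That space has the same dimension as $\mathcal Y$. So those lifts are dense in $\mathcal Y$, and $\mathcal Y$ is defined by an irreducible polynomial $Q$ involving $t_r$.

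Suppose $r=1$. Then $\mathcal Y$ is a surface, generically finite over $X$. The $C_m^{(1)}$ are infinitely many algebraic leaves of the foliation $dt-t_1ds=0$ on it. By Jouanolou's theorem [Jo78], this foliation has a rational first integral. Its leaves therefore have bounded degree, which contradicts Lemma 2.3(b). So $r\ge2$.

By (D3), choose $j\ge1$ with $S'=\{m\in S:m+j\in S\}$ large, and put $F=f^j$. For all but finitely many $m\in S'$, the differential $F^*P$ vanishes on the jets of $C_{m+j}$. These jets are dense in $\{P=0\}$. So $P$ divides $F^*P$. Both are nonzero and have the same weight, so their ratio lies in $\mathbb C(X)^\times$. ∎

**Proposition 5.2.** *After shrinking $X^\circ$, every iterate $F^n$ is étale on $X^\circ\cap F^{-n}(X^\circ)$.*

*Proof.* We may assume that the coefficients of $P$ are regular on $X^\circ$ and that one of them equals $1$. Call a local vector field $\xi=\alpha\,\partial_s+\beta\,\partial_t$ a *symmetry* if the Lie derivative $L_\xi P$ is a function times $P$. This condition is a finite system of linear partial differential equations for $(\alpha,\beta)$, of order at most $r$, with regular coefficients.

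**Step 1: the symmetries form a local system.** The terms of $L_\xi P$ containing $r$-th derivatives of $\alpha$ and $\beta$ are
$$\frac{\partial P}{\partial s^{(r)}}\,(s'\partial_s+t'\partial_t)^r\alpha+\frac{\partial P}{\partial t^{(r)}}\,(s'\partial_s+t'\partial_t)^r\beta.$$
Since $r\ge2$,
$$t_r=\frac{t^{(r)}-t_1s^{(r)}}{(s')^r}+(\text{a function of the }(r-1)\text{-jet}).$$
At a general point of $\{P=0\}$ we have $\partial Q/\partial t_r\ne0$. There the pair $(\partial P/\partial s^{(r)},\partial P/\partial t^{(r)})$ is a nonzero multiple of $(-t_1,1)$.

Evaluating the symmetry condition at such a point gives a linear combination of our equations. Up to a nonzero factor, its principal symbol at a covector $(\sigma_1,\sigma_2)$ is
$$(\alpha,\beta)\longmapsto(\sigma_1+t_1\sigma_2)^r(\beta-t_1\alpha).$$
The hypersurface $\mathcal Y$ dominates $X^\circ\times\mathbb C^{r-1}$, and $r\ge2$. So, after shrinking $X^\circ$, infinitely many values of $t_1$ occur over every point. For a nonzero covector, the corresponding symbols have no common nonzero kernel vector.

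The characteristic variety of the system is therefore contained in the zero section. Its $\mathcal D$-module is then an algebraic vector bundle with integrable connection [HTT08, §2.2]. Let $\mathcal E$ be the dual bundle. The symmetries are the flat sections of $\mathcal E$. They form a local system on $X^\circ$, and every formal symmetry converges. Evaluation of symmetries is given by an algebraic bundle map
$$\mathrm{ev}:\mathcal E\to TX^\circ.$$
Shrink $X^\circ$ so that $\mathrm{ev}$ has constant rank.

**Step 2: $\mathrm{ev}$ is surjective.** By Lemma 2.2, the topological degree $\lambda^2$ of $f$ exceeds its first dynamical degree $\lambda$. For such maps the repelling periodic points are Zariski dense ([Gu05], [DNT15], applied on a resolution of $X$). Choose one, $y\in X^\circ$, and an iterate $g$ of $F$ fixing it. Near $y$, the differential $g^*P$ is a unit times $P$.

Let $\mathcal G_l$ be the Zariski closure of the group generated by $g$, inside the algebraic group of $l$-jets of automorphisms of $(X,y)$. For $l\ge r$, the elements of $\mathcal G_l$ preserve $P$ up to a factor, modulo $\mathfrak m_y^{\,l-r+1}$. This is because the condition is Zariski closed and holds for all powers of $g$. The maps $\mathcal G_{l+1}\to\mathcal G_l$ are surjective, and so are the induced maps of Lie algebras.

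Neither eigenvalue of $dg(y)$ is a root of unity. So both eigenvalue characters of $\mathcal G_1$ have nonzero differential, and $\operatorname{Lie}\mathcal G_1$ contains an invertible matrix. Lifting it through all the $\operatorname{Lie}\mathcal G_l$ gives a formal symmetry $\xi$ that vanishes at $y$ and has invertible linear part. By Step 1 it converges.

If $\mathrm{ev}$ had rank at most $1$, then near $y$ the field $\xi$ would be a function times a nonvanishing vector field. Its linear part would have rank at most $1$. So $\mathrm{ev}$ has rank $2$ everywhere on $X^\circ$.

**Step 3: étaleness.** Now let $g$ be any iterate of $F$, and let $y$ be any point with $y,g(y)\in X^\circ$. By Step 2, every tangent vector at $g(y)$ is the value of a local symmetry $\xi$.

Take a small ball $\Omega$ about $y$. On the complement of the critical locus in $\Omega$, the pullback $g^*\xi$ is a symmetry. This complement is connected, and the local system of symmetries is constant on $\Omega$. So $g^*\xi$ extends holomorphically to $\Omega$. By continuity,
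$$dg_y\big((g^*\xi)(y)\big)=\xi(g(y)).$$
Hence $dg_y$ is surjective. ∎

### End of the proof of Theorem 2

Let $R$ be the curve from Lemma 4.1(a). Choose curves $R_i$ for $i\in\mathbb Z$ with $R_0=R$ and $f(R_i)=R_{i+1}$. They are pairwise distinct, since $R$ is not preperiodic. So all but finitely many of them meet $X^\circ$.

Write $F=f^j$. For large $n$, a general point of $R_{-nj}$ lies in $X^\circ\cap F^{-2n}(X^\circ)$. But $F^{2n}$ is ramified along $R_{-nj}$, because $f$ is ramified along $R_0$. This contradicts Proposition 5.2. Theorem 2 is proved, and with it Theorem 1. ∎

## References

[Be93] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[BGHKST] R. Benedetto, D. Ghioca, B. Hutz, P. Kurlberg, T. Scanlon, T. Tucker, *Periods of rational maps modulo primes*, Math. Ann. 355 (2013).

[BGKT] R. Benedetto, D. Ghioca, P. Kurlberg, T. Tucker, *The dynamical Mordell–Lang conjecture*, arXiv:0712.2344.

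[BGT10] J. Bell, D. Ghioca, T. Tucker, *The dynamical Mordell–Lang problem for étale maps*, Amer. J. Math. 132 (2010).

[BGT15] J. Bell, D. Ghioca, T. Tucker, *The dynamical Mordell–Lang problem for Noetherian spaces*, Funct. Approx. Comment. Math. 53 (2015).

[Bo77] F. Bogomolov, *Families of curves on a surface of general type*, Dokl. Akad. Nauk SSSR 236 (1977).

[De11] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[DNT15] T.-C. Dinh, V.-A. Nguyên, T. T. Truong, *Equidistribution for meromorphic maps with dominant topological degree*, Indiana Univ. Math. J. 64 (2015).

[Fa14] N. Fakhruddin, *The algebraic dynamics of generic endomorphisms of $\mathbb P^n$*, Algebra Number Theory 8 (2014).

[FW84] G. Faltings, G. Wüstholz et al., *Rational Points*, Vieweg, 1984.

[GG80] M. Green, P. Griffiths, *Two applications of algebraic geometry to entire holomorphic mappings*, The Chern Symposium 1979, Springer, 1980.

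[Gr88] M. Gromov, *Rigid transformations groups*, in Géométrie différentielle, Hermann, 1988.

[GT09] D. Ghioca, T. Tucker, *Periodic points, linearizing maps, and the dynamical Mordell–Lang problem*, J. Number Theory 129 (2009).

[Gu05] V. Guedj, *Ergodic properties of rational mappings with large topological degree*, Ann. of Math. 161 (2005).

[HTT08] R. Hotta, K. Takeuchi, T. Tanisaki, *D-Modules, Perverse Sheaves, and Representation Theory*, Birkhäuser, 2008.

[Jo78] J.-P. Jouanolou, *Hypersurfaces solutions d'une équation de Pfaff analytique*, Math. Ann. 232 (1978).

[Mo00] A. Moriwaki, *Arithmetic height functions over finitely generated fields*, Invent. Math. 140 (2000).

[Po14] B. Poonen, *$p$-adic interpolation of iterates*, Bull. London Math. Soc. 46 (2014).

[Se65] J.-P. Serre, *Zeta and $L$ functions*, in Arithmetical Algebraic Geometry, Harper & Row, 1965.

[Se09] J.-P. Serre, *A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank 2 over an arbitrary field*, Mosc. Math. J. 9 (2009).

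[Xi17] J. Xie, *The dynamical Mordell–Lang conjecture for polynomial endomorphisms of the affine plane*, Astérisque 394 (2017).

[Xi23] J. Xie, *Around the dynamical Mordell–Lang conjecture*, arXiv:2307.05885.

[Xi25] J. Xie, *The existence of Zariski dense orbits for endomorphisms of projective surfaces*, J. Amer. Math. Soc. 38 (2025).

[XY25] J. Xie, S. Yang, *Height arguments toward the dynamical Mordell–Lang problem in arbitrary characteristic*, arXiv:2504.01563.

[XYZ26] J. Xie, S. Yang, A. Zheng, *Dynamical Mordell–Lang conjecture for split self-maps of affine curve times projective curve*, arXiv:2602.08608.

[YZ26] S. Yang, A. Zheng, *On the DML(1) property for regular endomorphisms of affine spaces: multiplicities of points at infinity*, arXiv:2610.05850. See also arXiv:2605.11676 and arXiv:2609.29107.

[Zh26] Y. Zhang, *On dynamical Mordell–Lang conjecture for split map*, arXiv:2609.07419.
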